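# The exact minimax risk over bounded variation and Besov balls for Gaussian, Poisson and multinomial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kolaczyk and Nowak showed that multiscale estimators come within logarithmic factors of the minimax risk over bounded variation and Besov balls, for Gaussian, Poisson and multinomial data. Later work reduced the gap to a constant factor. We reduce it to $1+o(1)$. The normalized minimax risk converges to a constant given by a variational formula, and this constant is the same in the three models. In each model a single estimator attains it for all radii and all orders of smoothness. Earlier results of this precision concern ellipsoids or balls defined through wavelet coefficients. Ours covers the total variation, Hölder, $L^p$-Sobolev and Besov balls themselves.

## 1. Results

### 1.1 Setting

Let $I_i=[i/N,(i+1)/N)$ for $0\le i<N$, and let $n=n_N\asymp N$. We use the three models of Kolaczyk and Nowak [11].

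- **(G)** The $X_i$ are independent normal with mean $N\int_{I_i}f$ and known variance $\sigma^2$. Put $\varepsilon^2=\sigma^2/N$.
- **(P)** The $X_i$ are independent Poisson with mean $n\int_{I_i}f^2$. Put $\varepsilon^2=1/(4n)$.
- **(M)** $(X_i)$ is multinomial with $n$ trials and probabilities $\int_{I_i}f^2$. Put $\varepsilon^2=1/(4n)$.

The loss is $\|\hat f-f\|^2$, where $\|\cdot\|$ is the $L^2$ norm. In (P) and (M), $f$ is the square root of the intensity or density, so this is squared Hellinger loss. Estimators need not belong to the parameter set.

Let $\Delta_u^r$ be the $r$th forward difference with step $u$. Let $\omega_r(f,t)_p=\sup_{0<u\le t}\|\Delta_u^rf\|_p$, where the norm is taken over the set on which the difference is defined. For $\alpha=(r,s,p,q)$ put
$$\Lambda(w)=\|t^{-s}w(t)\|_{L^q((0,\infty),\,dt/t)},\qquad |f|_\alpha=\Lambda\big(\omega_r(f,\cdot)_p\big).$$
Call $\alpha$ *admissible* if $r\ge1$ is an integer, $1\le p\le\infty$, $0<q\le\infty$, $s>\max(0,1/p-1/2)$, and either $s<r$, or $s=r$ and $q=\infty$.

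For $s<r$ this is the usual Besov seminorm; with $r=1$ and $p=q=\infty$ it is the Hölder seminorm. For $s=r$ it equals $\|f^{(r)}\|_p$ when $p>1$, and the total variation of $f^{(r-1)}$ when $p=1$. We write $\mathrm{BV}=(1,1,1,\infty)$.

For $V>0$ and $b_0<b_1$ let
$$\mathcal F=\{f:[0,1]\to[b_0,b_1]\ :\ |f|_\alpha\le V\},\qquad \rho_N=V^{2/(2s+1)}\varepsilon^{4s/(2s+1)}.$$
In (P) and (M) we assume $b_0>0$, as in [11]. In (M) we also assume $b_0<1<b_1$ and add the constraint $\|f\|=1$.

### 1.2 Previous results

Theorems 4–6 and Corollary 1 of [11] bound the risk by $\rho_N$ times a power of $\log N$, for BV and for $s<1$.

The order $\rho_N$ without logarithms is known. For Gaussian data see Donoho and Johnstone [8] and Mammen and van de Geer [14]. For Hellinger loss see Baraud and Birgé [3] and Birgé [4], who need no positive lower bound on $f$. For the classes above, these results determine the risk up to constant factors.

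Exact $L^2$ asymptotics are known in two main settings.

1. *Ellipsoids.* This is Pinsker's theorem [18]. Adaptation is due to Efromovich and Pinsker [9], and the regression version to Nussbaum [16]. See [1] for a recent extension, still for Hilbert norms.
2. *Besov bodies,* which are balls for weighted $\ell^q(\ell^p)$ norms of wavelet coefficients. Donoho and Johnstone [8] found the exact asymptotics, which involve a periodic function of $\log\varepsilon$. Zhang [20] completed the range of indices and proved exact adaptation.

A Besov body agrees with a function-space ball only up to equivalence of norms, and the total variation ball merely lies between two different bodies. The constant is lost in both comparisons. Zhang [20, §3.6] notes that on such intermediate classes his estimator attains the rate but may not attain the constant. To our knowledge, even convergence of the normalized minimax risk was not known for the total variation ball or the Lipschitz ball.

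### 1.3 New results

Let $U$ be a random element of a Hilbert space that takes finitely many values. Let $Y_\gamma=\sqrt\gamma\,U+Z$, where $Z$ is independent standard white noise. Write
$$\operatorname{mmse}(U;\gamma)=E\|U-E[U\mid Y_\gamma]\|^2,\qquad \operatorname{mmse}(U)=\operatorname{mmse}(U;1).$$

A *tile* of length $L$ is a random function $G$ with finitely many values in $L^\infty[0,L)$. We regard it as an element of $L^2[0,L)$. Let $\bar G$ be the function on $[0,\infty)$ obtained by placing independent copies of $G$ end to end. Put
$$\bar w_G(t)=\sup_{0<u\le t}\Big(\frac1L\,E\int_0^L|\Delta_u^r\bar G|^p\Big)^{1/p},$$
with the essential supremum when $p=\infty$. Define
$$\kappa_\alpha=\sup\Big\{\frac{\operatorname{mmse}(G)}L:\ L>0,\ G\text{ a tile of length }L,\ \Lambda(\bar w_G)\le1\Big\}.\tag{1}$$

**Theorem A.** For every admissible $\alpha$, $0<\kappa_\alpha<\infty$. In each of (G), (P), (M) there is an estimator $\hat f_N$, not depending on $\alpha,V,b_0,b_1$, such that for all of these parameters
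$$\lim_{N\to\infty}\rho_N^{-1}\inf_{\tilde f}\sup_{f\in\mathcal F}E\|\tilde f-f\|^2
=\lim_{N\to\infty}\rho_N^{-1}\sup_{f\in\mathcal F}E\|\hat f_N-f\|^2=\kappa_\alpha .$$

The theorem includes $s\le1/2$ and discontinuous functions, where the asymptotic equivalence theorem of [17] does not apply.

**Theorem B.** We have
$$0.49<\Big(\frac3{8\pi}\Big)^{1/3}\le\kappa_{\rm BV}\le\Big(\frac{2\pi^2}3\Big)^{1/3}<1.88.$$

For comparison, Pinsker's constant for the ball $\|f'\|_2\le V$ is $(3/(4\pi^2))^{1/3}\approx0.42$.

In [11] the smoothness constraint is placed on the intensity $\theta=f^2$, and the target is the vector of cell averages $\theta_i=N\int_{I_i}\theta$. The next result uses that formulation, with the losses of [11, Corollary 1] up to normalization.

**Corollary C.**

(i) In (G), with $\theta=f$, the minimax risk for $N^{-1}\sum(\hat\theta_i-\theta_i)^2$ over $\mathcal F$ is asymptotic to $\kappa_\alpha\rho_N$. Over all functions of total variation at most $V$, it is asymptotic to $\kappa_{\rm BV}(V\sigma^2/N)^{2/3}$.

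(ii) In (P), let $r=1$ and $0<c_0<c_1$. The minimax risk for $N^{-1}\sum(\hat\theta_i^{1/2}-\theta_i^{1/2})^2$ over $\{c_0\le\theta\le c_1,\ |\theta|_\alpha\le V\}$ is asymptotic to
$$\frac{\kappa_\alpha}4\,(V^2/c_0)^{1/(2s+1)}\,n^{-2s/(2s+1)}.$$

In both cases the cell averages of $\hat f_N$ attain the constant.

We do not obtain a closed form for $\kappa_{\rm BV}$. In (M), exactness is proved for smoothness measured on $\sqrt\theta$. If it is measured on $\theta$, we obtain the expression in (ii) as an upper bound only.

**Method.** We cut $f$ into blocks that are long compared with the critical bandwidth, and learn one multivariate denoiser for all blocks. As in compound decision theory [19, 20], its risk is the Bayes risk of the empirical distribution of the blocks. The difficulty is that blocks drawn independently from this distribution do not fit together, so they do not form a prior on $\mathcal F$. Section 3 modifies them so that they fit, with asymptotically no increase in the seminorm. The modification may be large in $L^2$, but it carries little mutual information. Lemma 2 shows that this suffices.

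## 2. Preliminaries

Fix $\alpha$. Write $\kappa=\kappa_\alpha$, $p_0=\min(p,2)$ and $\tau=p_0(s+1/2)$. Admissibility gives $\tau>1$. Constants $c,C$ may change from line to line.

### 2.1 Moduli of smoothness

We use four standard facts for a function $g$ on an interval $A$ [7, Chapters 2 and 6].

- **(F1)** Whitney's inequality: $\inf_{\deg P<r}\|g-P\|_p\le C\omega_r(g,|A|)_p$.
- **(F2)** For $p<\infty$ and $t\le|A|$, $\ \omega_r(g,t)_p^p\le Ct^{-1}\int_0^t\|\Delta_u^rg\|_p^p\,du$.
- **(F3)** Marchaud's inequality: if $t\le1\le|A|$ and $1\le k<r$, then
$$\omega_k(g,t)_p\le Ct^k\Big(\|g\|_p+\int_t^1\omega_r(g,v)_p\,v^{-k-1}dv\Big).$$
- **(F4)** $\sup_{u>0}u^{-r}\|\Delta_u^rg\|_p=\lim_{u\to0}u^{-r}\|\Delta_u^rg\|_p=\|g^{(r)}\|_p$. For $p=1$, the last term is the total mass of the measure $|g^{(r)}|$ on the interior of $A$.

The functional $\Lambda^{\min(q,1)}$ is subadditive. If $w$ is nondecreasing, then $w(t)\le C\Lambda(w)t^s$.

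**Lemma 1.** Let $P$ be averaging over a partition of $[0,1)$ into intervals with lengths in $[t/2,t]$, where $t\le N^{-1+o(1)}$. Then $\|f-Pf\|^2=o(\rho_N)$ uniformly on $\mathcal F$. If $f\ge0$, the same holds for $\|f-(P(f^2))^{1/2}\|^2$.

*Proof.* Write the variance of $f$ on each interval as a double integral. This gives $\|f-Pf\|^2\le2\omega_1(f,t)_2^2$. By boundedness of $f$ and (F3),
$$\omega_1(f,t)_2^2\le C\omega_1(f,t)_{p_0}^{p_0}\le C\big(t^{\min(s,1)}\log(e/t)\big)^{p_0}.$$
We have $p_0\min(s,1)>2s/(2s+1)$, because $\tau>1$ and $p_0\ge1$. This proves the first claim. For the second, use $0\le(P(f^2))^{1/2}-Pf\le(P((f-Pf)^2))^{1/2}$. ∎

### 2.2 The Gaussian channel

Until Lemma 4, all signals and side information take finitely many values and are independent of the noise. Let $\mathcal I(U;\gamma)$ be the mutual information between $U$ and $Y_\gamma$, and let $\mathcal I(U)=\mathcal I(U;1)$. Write $\operatorname{Ent}$ for Shannon entropy.

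The identity of Guo, Shamai and Verdú [10] states that
$$\frac d{d\gamma}\mathcal I(U;\gamma)=\frac12\operatorname{mmse}(U;\gamma).\tag2$$
The right side is nonincreasing in $\gamma$. Hence $\operatorname{mmse}(U)\le2\mathcal I(U)$, and $\mathcal I(U;\gamma)\le\gamma\mathcal I(U)$ for $\gamma\ge1$.

We write "$\mid W$" when a variable $W$ is also observed, and average over $W$. Identity (2) still holds, and the chain rule gives
$$\mathcal I(U;\gamma\mid W)\le\mathcal I(U;\gamma)\le\mathcal I(U;\gamma\mid W)+\operatorname{Ent}(W).\tag3$$

Information is subadditive over channels with independent noises. In particular, $\mathcal I(U)$ is at most the sum of the informations of the components of $U$ in any orthogonal decomposition. Also,
$$\mathcal I(U_1+U_2;\gamma)\le\mathcal I(U_1;\gamma_1)+\mathcal I(U_2;\gamma_2)\qquad\text{if }\gamma^{-1}=\gamma_1^{-1}+\gamma_2^{-1}.\tag4$$
To see this, add the two observations $U_i+\gamma_i^{-1/2}Z_i$ and apply the data processing inequality.

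**Lemma 2 (stability).** For $0<\delta\le1/4$,
$$\operatorname{mmse}(U)\le(1+3\delta)\operatorname{mmse}(\tilde U;1-2\delta\mid W)+4\delta^{-3}\mathcal I(U-\tilde U)+2\delta^{-1}\operatorname{Ent}(W).$$

*Proof.* Define $\gamma_\pm$ by $\gamma_+^{-1}=1-\delta^2$ and $\gamma_-^{-1}=(1-\delta)^{-1}+\delta^2$. Then $\gamma_+-\gamma_-\le\delta+3\delta^2$ and $\gamma_-\ge1-2\delta$. Put $x=\delta^{-2}\mathcal I(U-\tilde U)$. By (4),
$$\mathcal I(U;1)\le\mathcal I(\tilde U;\gamma_+)+x,\qquad \mathcal I(\tilde U;\gamma_-)\le\mathcal I(U;1-\delta)+x.$$
Now (2) and (3) give
$$\begin{aligned}\tfrac\delta2\operatorname{mmse}(U)&\le\mathcal I(U;1)-\mathcal I(U;1-\delta)\\
&\le\mathcal I(\tilde U;\gamma_+\mid W)-\mathcal I(\tilde U;\gamma_-\mid W)+\operatorname{Ent}(W)+2x\\
&\le\tfrac12(\delta+3\delta^2)\operatorname{mmse}(\tilde U;1-2\delta\mid W)+\operatorname{Ent}(W)+2x.\qquad∎\end{aligned}$$

**Lemma 3.** Let $0<\beta<1$. If $K$ is integer valued, then $\operatorname{Ent}(K)\le C_\beta(E|K|)^\beta$. If $U$ is real valued and $1\le a\le2$, then $\mathcal I(U)\le C_\beta(E|U|^a)^\beta$.

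*Proof.* Put $x=E|K|$. The geometric law maximizes entropy for a given mean, so
$$\operatorname{Ent}(K)\le\log(1+x)+x\log(1+1/x)+\min(1,x)\log2\le C_\beta x^\beta.$$
Now let $K$ be $U$ rounded toward zero. Then $|K|\le|U|^a$ and $(U-K)^2\le\min(1,|U|^a)$. By (2) and (3), $\mathcal I(U)\le\operatorname{Ent}(K)+\frac12E(U-K)^2$, and the claim follows. ∎

Let $\Psi_D$ be a countable family of compactly supported Lipschitz maps $\mathbb R^D\to\mathbb R^D$ that is uniformly dense among continuous maps vanishing at infinity. For example, take multilinear interpolants of finitely supported rational data on dyadic grids. For a standard normal vector $Z$ put
$$R_\psi(u)=E|Z+\psi(u+Z)|^2 .$$
This function is bounded and continuous. For any law $\nu$ on $\mathbb R^D$ and $U\sim\nu$, define $\operatorname{mmse}(\nu)=E|Z-E[Z\mid U+Z]|^2$. For finitely supported $\nu$ this equals $\operatorname{mmse}(U)$.

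**Lemma 4.** We have $\operatorname{mmse}(\nu)=\inf_{\psi\in\Psi_D}\int R_\psi\,d\nu$, and $\operatorname{mmse}(\nu)$ is weakly continuous in $\nu$.

*Proof.* The first claim holds because $\Psi_D$ is dense in $L^2$ of every probability measure.

Let $\varphi$ be the standard normal density and $g_\nu=\varphi*\nu$. Then $\operatorname{mmse}(\nu)=D-\int|\nabla g_\nu|^2/g_\nu$. Under weak convergence the integrand converges pointwise. By Cauchy–Schwarz it is at most $\int|y-u|^2\varphi(y-u)\,d\nu(u)$. This majorant also converges pointwise, and its integral in $y$ is always $D$. Generalized dominated convergence completes the proof. ∎

### 2.3 Multiscale coefficients

Let $F$ be a finitely valued bounded random function defined on a subinterval of $[0,L)$. Put
$$\|F\|_*=\Big(L^{-1}E\int|F|^p\Big)^{1/p},\qquad w_F(t)=\sup_{0<u\le t}\|\Delta_u^rF\|_*,$$
integrating wherever the function is defined, with the essential supremum when $p=\infty$. For a tile $G$ we have $w_G\le\bar w_G$.

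We use Alpert's multiwavelets [2], which are the Haar functions when $r=1$. For a dyadic subinterval $A$ of $[0,L)$, consider the functions that are supported on $A$, are polynomials of degree $<r$ on each half of $A$, and are orthogonal to all polynomials of degree $<r$. They form a space of dimension $r$. Choose orthonormal bases of these spaces by translating and dilating one fixed basis. Let $d_A(g)\in\mathbb R^r$ be the coefficient vector of $g$.

Together with the polynomials of degree $<r$, these spaces decompose $L^2[0,L)$ orthogonally. Let $\Pi$ be the projection onto the polynomials. Let $Q_d$ be the projection onto the spaces with $|A|>2^{-d}L$. Its rank is $r(2^d-1)$.

**Lemma 5.** Let $\mathcal A$ be a family of at most $\vartheta L/t$ dyadic intervals of length $t$ in the domain of $F$, where $\vartheta\le1$. For $0<\beta<1$,
$$\sum_{A\in\mathcal A}E|d_A(F)|^{p_0}\le C\frac Lt\big(t^{1/2}w_F(t)\big)^{p_0},\tag5$$
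$$\frac1L\sum_{A\in\mathcal A}\mathcal I(d_A(F))\le C_\beta\,\vartheta^{1-\beta}\,t^{-1}\big(t^{1/2}w_F(t)\big)^{\beta p_0}.\tag6$$
If $w_F(t)\le Ct^s$, then for some $c>0$,
$$\frac1L\sum_{A\in\mathcal A}\mathcal I(d_A(F))\le C\min(t^c,t^{-c}).\tag7$$

*Proof.* The basis functions on $A$ are bounded by $Ct^{-1/2}$ and are orthogonal to polynomials of degree $<r$. Hölder's inequality, (F1) and (F2) give
$$|d_A(g)|^{p_0}\le Ct^{p_0/2-1}\,\frac1t\int_0^t\|\Delta_u^r(g|_A)\|_{p_0}^{p_0}\,du.$$
Sum over $A$, take expectations, and use $p_0\le p$. This proves (5). Lemma 3, applied to each coordinate, and Hölder's inequality give (6).

If $w_F(t)\le Ct^s$, the right side of (6) is at most $C_\beta t^{\beta\tau-1}$. Choose $\beta>1/\tau$ for $t\le1$ and $\beta<1/\tau$ for $t>1$. ∎

As $L\to\infty$, call a sequence of tiles $U_L$ *negligible* if $\mathcal I(U_L)=o(L)$. By (4), a sum of two negligible sequences is negligible. Lemma 3 with $a=1$ and small $\beta$ gives:

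> **(N)** Random polynomials of bounded degree with $E\|U_L\|\le L^C$ are negligible.

**Lemma 6.** We have $0<\kappa<\infty$. If a tile $G$ of length $L$ satisfies $\Lambda(\bar w_G)\le v$ with $v>0$, then
$$\operatorname{mmse}(G;\gamma)\le\kappa L\,v^{2/(2s+1)}\gamma^{-2s/(2s+1)}.\tag8$$

*Proof.* For positivity, take $G=\pm g$ with a random sign, where $g\ne0$ is small, smooth and compactly supported.

For finiteness, let $\Lambda(\bar w_G)\le1$. Let $F$ be the tile of length $kL$ formed from $k$ independent copies of $G$. Then $w_F\le\bar w_G\le Ct^s$. Sum (7) over all levels and apply (N) to $\Pi F$. This gives
$$k\operatorname{mmse}(G)=\operatorname{mmse}(F)\le2\mathcal I(F)\le CkL+o(k),$$
where $C$ depends only on $\alpha$. Let $k\to\infty$.

For (8), put $\ell=(\gamma v^2)^{-1/(2s+1)}$ and $G_1(x)=\sqrt{\gamma\ell}\,G(\ell x)$. This tile has length $L/\ell$. It satisfies $\Lambda(\bar w_{G_1})\le1$ and $\operatorname{mmse}(G_1)=\gamma\operatorname{mmse}(G;\gamma)$. Apply (1). ∎

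## 3. Gluing

The hypothesis of the next proposition controls differences inside the tile only. Independent copies of $F$ need not fit together.

**Proposition 7.** For every $\eta>0$ there is $L_0$ with the following property. If $L\ge L_0$, $2^d\ge L^2$, and $F$ is a tile of length $L$ with $\Lambda(w_F)\le1$, then
$$\operatorname{mmse}(Q_dF)\le(\kappa+\eta)L.$$

*Proof.* It suffices to show that $\limsup L^{-1}\operatorname{mmse}(Q_dF)\le\kappa$ along any sequence of such triples $(L,d,F)$ with $L\to\infty$. Subtracting $\Pi F$ changes neither $w_F$ nor $Q_dF$, so assume $\Pi F=0$. Then $F-Q_dF$ involves only levels $t\le1/L$, and is negligible by (7).

We construct a tile $\tilde F$ and a variable $W$ such that:

(a) $F-\tilde F$ is negligible and $\operatorname{Ent}(W)=o(L)$;

(b) for each fixed $\gamma>0$, $\ \operatorname{mmse}(\tilde F;\gamma\mid W)\le(\kappa+o(1))\gamma^{-2s/(2s+1)}L$.

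Given these, apply Lemma 2 with $U=Q_dF$ and $\tilde U=\tilde F$. Let $L\to\infty$ and then $\delta\to0$.

### Case 1: $s=r$ and $q=\infty$

By (F4), $\mu=F^{(r)}$ satisfies $\|\mu\|_*\le1$. In particular $E|\mu|((0,L))\le L$. For $0\le k<r$ put
$$a_k=\int_{(0,L)}(x/L)^k\,d\mu,\qquad W_k=\lfloor a_k\rfloor,\qquad W=(W_k)_{k<r}.$$
Since $E|W_k|\le L+1$, Lemma 3 gives $\operatorname{Ent}(W)=o(L)$.

Let $P_0,\dots,P_{r-1}$ be the polynomials of degree $<r$ dual to the monomials in $L^2[0,1]$. Put
$$P(x)=L^{-1}\sum_k(W_k-a_k)P_k(x/L).$$
The measure $\tilde\mu=\mu+P\,dx$ satisfies $\int(x/L)^k\,d\tilde\mu=W_k$ and $\|\tilde\mu\|_*\le1+C/L$. Let $\tilde F$ be its $r$-fold primitive from $0$:
$$\tilde F(x)=\int_{(0,x]}\frac{(x-y)^{r-1}}{(r-1)!}\,d\tilde\mu(y).$$
If $F^0$ is the same primitive of $\mu$, then $F=F^0-\Pi F^0$. Hence $E\|F\|$ and $E\|\tilde F\|$ are $O(L^{r+1/2})$. The difference $F-\tilde F$ is a polynomial of degree $<2r$, so (N) proves (a).

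Define the Prouhet–Thue–Morse signs $e_j=\pm1$ by
$$\sum_{j=0}^{2^r-1}e_jz^j=\prod_{i=0}^{r-1}(1-z^{2^i}).$$
This polynomial has a zero of order $r$ at $1$, so $\sum_je_jj^k=0$ for $k<r$.

Take copies $(\tilde\mu_j,\tilde F_j)$, $0\le j<2^r$, of $(\tilde\mu,\tilde F)$ that are conditionally independent given $W$. Let $\lambda$ be the measure obtained by placing $e_j\tilde\mu_j$ on $(jL,(j+1)L)$. For $k<r$, the integral $\int(x+jL)^k\,d\tilde\mu_j(x)$ is a polynomial in $j$ of degree at most $k$, with coefficients depending only on $W$. Therefore all moments of $\lambda$ of order $<r$ vanish.

The $r$-fold primitive $G$ of $\lambda$ thus vanishes outside $[0,2^rL]$. Regard it as a tile of length $2^rL$. Then $\bar G^{(r)}$ is a concatenation of copies of $\lambda$, with no boundary terms. Since $u^{-r}\Delta_u^r\bar G$ is an average of translates of $\bar G^{(r)}$, we get $\Lambda(\bar w_G)\le1+C/L$.

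On its $j$th subinterval, $G$ equals a translate of $e_j\tilde F_j$ plus a polynomial. That polynomial depends only on the moments of the earlier measures, and hence only on $W$. Consequently
$$2^r\operatorname{mmse}(\tilde F;\gamma\mid W)=\operatorname{mmse}(G;\gamma\mid W)\le\operatorname{mmse}(G;\gamma).$$
Now (8) proves (b).

### Case 2: $s<r$

Here $W$ is constant. We remove the low frequencies of $F$ and then cut off its ends. A filter at one scale could increase the seminorm by a fixed factor, so we average filters over many scales.

*Step 1: filtering.* Let $\zeta$ be a sum of $r$ independent uniform variables on $[0,1]$. On $[0,L-r^2K)$ define the Steklov mean
$$S_KF(x)=\sum_{i=1}^r(-1)^{i+1}\binom ri E_\zeta F(x+iK\zeta).$$
We have $F-S_KF=(-1)^rE_\zeta\Delta^r_{K\zeta}F$. The $r$th derivative of $E_\zeta F(\cdot+iK\zeta)$ is $(iK)^{-r}\Delta_{iK}^rF$. Hence
$$\|F-S_KF\|_*\le w_F(rK),\qquad w_{S_KF}(t)\le C(t/K)^rw_F(rK).\tag9$$

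Let $M=\lfloor\sqrt{\log L}\rfloor$, so that $4^M=L^{o(1)}$. On $[0,L-r^24^M)$ put
$$H=\frac1M\sum_{m=M+1}^{2M}(F-S_{2^m}F).$$
By (9),
$$\|H\|_*\le L^{o(1)},\qquad w_{F-H}(t)\le Ct^r2^{-M(r-s)}.\tag{10}$$

Put $a_m=2^{-ms}w_F(r2^m)$. Since $w_F$ is nondecreasing, $\|(a_m)\|_{\ell^q}\le C$. Use the first bound in (9) when $2^m\le t$, and the second when $2^m>t$. This gives
$$t^{-s}w_H(t)\le t^{-s}w_F(t)+\frac CM\sum_m a_m\min\{(t/2^m)^{r-s},(t/2^m)^{-s}\}.$$
For $t\in[2^k,2^{k+1})$ the sum is at most $C\sum_ma_m2^{-c|k-m|}$. Convolution with $(2^{-c|k|})$ is bounded on $\ell^q$ for all $0<q\le\infty$. The last term therefore has $L^q(dt/t)$ quasi-norm $O(1/M)$, and
$$\Lambda(w_H)\le1+o(1).\tag{11}$$

*Step 2: cutting off.* Choose a smooth $\chi$ with $0\le\chi\le1$ that is supported in $[\sqrt L,L-\sqrt L]$, equals $1$ on $[2\sqrt L,L-2\sqrt L]$, and satisfies $|\chi^{(k)}|\le CL^{-k/2}$ for $k\le r$. Let $\tilde F=G=\chi H$, extended by zero to $[0,L)$.

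Suppose $u\le L^{1/4}$ and $L$ is large. A nonzero difference $\Delta_u^r\bar G(x)$ then involves only one copy of $G$, and only points in the domain of the corresponding $H$. The discrete Leibniz rule reads
$$\Delta_u^r(\chi H)(x)=\sum_{k=0}^r\binom rk\Delta_u^k\chi(x)\,\Delta_u^{r-k}H(x+ku).$$
The term $k=0$ has $\|\cdot\|_*$ norm at most $w_H(u)$. For the other terms use $|\Delta_u^k\chi|\le C(u/\sqrt L)^k$.

If $1\le u\le L^{1/4}$, these terms have total norm at most $L^{-1/4+o(1)}$, by (10).

If $u\le1$, apply (F3) to each value of $H$, and then Minkowski's inequality and (F2). With (10) and (11) this gives
$$\|\Delta_u^{r-k}H\|_*\le L^{o(1)}u^{\min(r-k,s)}\log(e/u)\qquad(1\le k\le r).$$
Fix $s_1$ with $s<s_1<\min(r,s+1)$. The terms with $k\ge1$ then have total norm at most $L^{-1/2+o(1)}u^{s_1}$.

For $u>L^{1/4}$ use the trivial bound $2^r\|G\|_*\le L^{o(1)}$. Altogether,
$$\bar w_G(t)\le w_H(t)+L^{o(1)}\Big(L^{-1/4}\min(t^{s_1},1)+\mathbf 1\{t>L^{1/4}\}\Big).$$
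The value of $\Lambda$ on the last term is at most $L^{o(1)}(L^{-1/4}+L^{-s/4})=o(1)$. Thus $\Lambda(\bar w_G)\le1+o(1)$, and (8) proves (b).

*Step 3: the change is negligible.* The polynomial $\Pi(F-G)=-\Pi G$ is negligible by (10) and (N). Also $w_{F-G}(t)\le Ct^s$.

Fix $R>1$. By (7), the levels $t\notin[1/R,R]$ contribute at most $CR^{-c}L$ to $\sum_A\mathcal I(d_A(F-G))$. The number of remaining levels is bounded in terms of $R$. At each of them there are two kinds of intervals.

- On intervals contained in $[2\sqrt L,L-2\sqrt L]$ we have $F-G=F-H$. They contribute $o(L)$, by (6) and (10).
- The other intervals form a fraction $\vartheta=O(L^{-1/2})$ of the level. They contribute $o(L)$, by (6).

Letting $R\to\infty$ proves (a). ∎

## 4. The upper bound in Theorem A

We treat (G) and (P) first. The estimator below uses auxiliary randomization. Taking its conditional expectation given the data removes the randomization without increasing the risk.

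### 4.1 A common form for the data

Let $\pi_2=1/\log N$, $\pi_1=1-\pi_2$, and $\varepsilon_l^2=\varepsilon^2/\pi_l$. Split the data into two independent samples.

In (P), assign each count to sample $l$ with probability $\pi_l$. In (G), follow [15] and take
$$X_i+\sigma\sqrt{\pi_2/\pi_1}\,z_i\qquad\text{and}\qquad X_i-\sigma\sqrt{\pi_1/\pi_2}\,z_i,$$
where the $z_i$ are new independent standard normal variables.

Put $k_N=\lceil e^{\sqrt{\log N}}\rceil$. Group consecutive cells into bins $B$, each containing between $k_N$ and $2k_N$ cells. Define a step function $Y_l$ from sample $l$ as follows. In (G), its value on $B$ is the average of the observations in $B$. In (P), its value is
$$\frac{T(S_B)}{\sqrt{\pi_ln|B|}},\qquad T(k)=\frac{\Gamma(k+1)}{\Gamma(k+1/2)},$$
where $S_B$ is the count of sample $l$ in $B$. Taking roots of binned counts is classical; see [5]. We use $T$ because its bias is exponentially small, which permits very short bins.

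**Lemma 8.** Uniformly on $\mathcal F$, we have $\|EY_l-f\|^2=o(\rho_N)$ and
$$Y_l=EY_l+\varepsilon_l\xi_l,\qquad \xi_l=\sum_B\xi_{l,B}|B|^{-1/2}\mathbf 1_B.$$
The $\xi_{l,B}$ are independent, centered and uniformly sub-Gaussian. Their variances tend to $1$ uniformly.

*Proof.* In (G) this follows from Lemma 1. For (P), let $S$ be Poisson with mean $\lambda$. The power series of the error function gives
$$ET(S)=e^{-\lambda}\sum_{k\ge0}\frac{\lambda^k}{\Gamma(k+1/2)}=\frac{e^{-\lambda}}{\sqrt\pi}+\sqrt\lambda\operatorname{erf}(\sqrt\lambda)=\sqrt\lambda+O(e^{-\lambda}).$$
Every bin has $\lambda\ge ck_N/\log N$, which grows faster than $\log N$. Lemma 1 now gives the bias bound.

Log-convexity of $\Gamma$ gives $\sqrt k\le T(k)\le\sqrt{k+1/2}$. Chernoff's bound gives $\Pr(|\sqrt S-\sqrt\lambda|>x)\le2e^{-x^2}$. Thus $2(T(S)-ET(S))$ is uniformly sub-Gaussian. By the delta method it tends in law to $N(0,1)$ as $\lambda\to\infty$, so its variance tends to $1$. ∎

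In particular, for unit vectors $e\in L^2$, the variables $\langle\xi_l,e\rangle$ are uniformly sub-Gaussian, with variance at most $1+o(1)$.

### 4.2 The estimator

A *rule* is a triple $(r,d,\psi)$ with integers $r,d\ge1$ and $\psi\in\Psi_D$, where $D=r(2^d-1)$. There are countably many rules. Let $\mathcal R_N$ be increasing sets of at most $\log N$ rules whose union contains every rule. Choose $J$ with $k_N/N\le2^{-J}<2k_N/N$.

For each rule in $\mathcal R_N$ and each $0\le j\le J-d$, form a candidate estimate. Expand $Y_1$ in the multiwavelets of order $r$ on $[0,1)$, and proceed as follows.

1. Keep the polynomial part and all coefficients with $|A|>2^{-j}$. These are $r2^j$ coefficients.
2. For each dyadic $A$ of length $2^{-j}$, collect the coefficients of $Y_1/\varepsilon_1$ on all $A'\subseteq A$ with $|A'|>2^{-j-d}$ into a vector $y_A\in\mathbb R^D$. Estimate the corresponding coefficients of $f$ by $\varepsilon_1(y_A+\psi(y_A))$.
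3. For $d\le\ell<J-j$, soft-threshold the coefficients with $|A|=2^{-j-\ell}$ at $\ell\varepsilon_1$. Thresholds growing with the level appear in [6].
4. Set all finer coefficients to zero.

Let $\hat f_N$ be the candidate closest to $Y_2$ in $L^2$. In (P), take its positive part, which can only reduce the loss.

There are $K=O(\log^2N)$ candidates $g_1,\dots,g_K$. Let $g_{\hat k}$ be the selected one, put $\mu=EY_2$, and fix $k$. By minimality,
$$\|g_{\hat k}-\mu\|^2-\|g_k-\mu\|^2\le2\varepsilon_2\langle\xi_2,g_{\hat k}-g_k\rangle\le2\varepsilon_2\zeta\,\big(\|g_{\hat k}-\mu\|+\|g_k-\mu\|\big).$$
Here $\zeta=\max_i|\langle\xi_2,g_i-g_k\rangle|/\|g_i-g_k\|$, with $0/0=0$. Hence $\|g_{\hat k}-\mu\|\le\|g_k-\mu\|+2\varepsilon_2\zeta$.

The candidates are independent of $\xi_2$, so $E\zeta^2\le CK$. Since $\varepsilon_2^2K=o(\rho_N)$, Lemma 8 gives
$$\big(E\|\hat f_N-f\|^2\big)^{1/2}\le\min_k\big(E\|g_k-f\|^2\big)^{1/2}+o(\rho_N^{1/2})\tag{12}$$
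uniformly on $\mathcal F$.

### 4.3 A good candidate

Take $f=f_N\in\mathcal F$ along a subsequence realizing the upper limit of the normalized maximal risk. We may pass to further subsequences.

Fix $\eta>0$, and take $L_0\ge r/\eta$ as in Proposition 7. Define $h$ by $V^2h^{2s+1}=\varepsilon_1^2$. Choose $j$ such that $L=2^{-j}/h\in[L_0,2L_0)$. Then
$$\varepsilon_1^2\,2^jL=\varepsilon_1^2/h\sim\rho_N.\tag{13}$$

Choose $A=[x_A,x_A+2^{-j})$ uniformly among the dyadic intervals of that length. Define the tile
$$F(x)=\frac{f(x_A+hx)}{Vh^s},\qquad0\le x<L.$$
A change of variables gives $w_F(t)\le\omega_r(f,ht)_p/(Vh^s)$. Thus $\Lambda(w_F)\le1$. The multiwavelet coefficients of $F$ are those of $f/\varepsilon_1$ inside $A$.

Consider the candidate at level $j$ with rule $(r,d,\psi)$. The parameters $d$ and $\psi$ are chosen below and do not depend on $N$. The candidate is a $(1+\operatorname{Lip}\psi)$-Lipschitz function of $Y_1\in L^2$. By Lemma 8, replacing $Y_1$ by $f+\varepsilon_1\xi_1$ changes its root mean squared error by $o(\rho_N^{1/2})$. We make this replacement and bound the four parts of the risk, each divided by $\varepsilon_1^22^jL$.

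*Parts 1 and 4.* Part 1 contributes at most $(1+o(1))r/L\le\eta+o(1)$. Part 4 contributes $o(1)$ by Lemma 1, because the retained space contains the step functions at level $J$.

*Part 3.* Suppose $u+z$ is soft-thresholded at $\ell\ge1$. The error is at most $\min(|u|,2\ell)$ if $|z|\le\ell$, and at most $2|z|$ otherwise. For sub-Gaussian $z$, the mean squared error is therefore at most $4\ell^2|u|^{p_0}+Ce^{-c\ell^2}$. By (5), Part 3 contributes at most
$$C\sum_{\ell\ge d}\Big(\ell^2(L2^{-\ell})^{\tau-1}+L^{-1}2^\ell e^{-c\ell^2}\Big).$$
Fix $d$ so large that this is at most $\eta$ for all $L\in[L_0,2L_0)$, and that $2^d\ge4L_0^2$.

*Part 2.* Write $y_A=u_A+Z_A$, where $u_A$ is the signal. Then $Z_A=\sum_B\xi_{1,B}v_{A,B}$ for deterministic vectors $v_{A,B}$.

The bins have length $o(2^{-j})$, so $\max_B|v_{A,B}|\to0$. The matrix $\sum_Bv_{A,B}v_{A,B}^{\mathsf T}$ is the Gram matrix of the bin averages of the $D$ basis functions, so it tends to the identity. By Lyapunov's theorem and convergence of second moments, $Z_A$ tends to $N(0,\mathrm{Id})$ in quadratic Wasserstein distance, uniformly in $A$.

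The maps $z\mapsto z+\psi(u+z)$ are Lipschitz and bounded at $z=0$, uniformly in $u$. Hence Part 2 contributes
$$L^{-1}\int R_\psi\,d\nu_N+o(1),$$
where $\nu_N$ is the empirical law of the $u_A$. This is also the law of the coefficient vector of $Q_dF$.

By (5), the laws $\nu_N$ have bounded $p_0$th moments. Pass to a subsequence on which $\nu_N\to\nu$ weakly. By Lemma 4, choose $\psi$ with $\int R_\psi\,d\nu\le\operatorname{mmse}(\nu)+\eta L_0$. Lemma 4 and Proposition 7 then give
$$L^{-1}\int R_\psi\,d\nu_N\le L^{-1}\operatorname{mmse}(\nu_N)+\eta+o(1)\le\kappa+2\eta+o(1).$$

The rule $(r,d,\psi)$ eventually belongs to $\mathcal R_N$. By (12) and (13), the upper limit of the normalized maximal risk is at most $\kappa+4\eta$. Since $\eta$ is arbitrary, the upper bound holds in (G) and (P).

### 4.4 Multinomial data

Let $n_0=n-n^{2/3}$, and draw $n'$ from the Poisson law with mean $n_0$. If $n'\le n$, keep a uniformly chosen subset of $n'$ trials. Apply the estimator for (P) with $n_0$ in place of $n$, and project the result onto the unit ball of $L^2$. If $n'>n$, return the constant $1$.

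The counts of the first $n'$ trials in an infinite sequence follow (P) exactly. Our procedure can be coupled to use these counts whenever $n'\le n$. Projection does not increase the loss, because $\|f\|=1$. The risk therefore exceeds the Poisson risk by at most $4\Pr(n'>n)\le4e^{-cn^{1/3}}$. Since $n_0\sim n$, the upper bound follows. ∎

## 5. The lower bound in Theorem A

We use the minimax Bayes method [18, 8]. Fix a tile $G$ of length $L$ with $\Lambda(\bar w_G)\le1$. Fix $0<V_1<V_2<V$ and a constant $f_0\in(b_0,b_1)$. Define $h$ and $a$ by
$$V_1^2h^{2s+1}=\varepsilon^2,\qquad a=V_1h^s.$$
Then $a^2h=\varepsilon^2$ and $a^2=(V_1/V)^{2/(2s+1)}\rho_N$. Take the prior
$$f(x)=f_0+a\bar G(x/h).$$
For large $N$, all its values lie in $[b_0,b_1]$.

**The prior concentrates on $\mathcal F$.** Fix $\eta>0$ and $U>0$, and first let $p<\infty$. For $u\le U$, the integral of $|\Delta_u^r\bar G|^p$ over one tile depends only on the values of that tile and the next $\lceil rU/L\rceil$ tiles. There are finitely many such words of positive probability. By the law of large numbers, with probability tending to $1$, each has empirical frequency at most $1+\eta/2$ times its probability.

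On that event, for large $N$,
$$\omega_r(f,ht)_p\le(1+\eta)\,a\,\bar w_G(t)\qquad\text{for all }t\le U.$$
For $p=\infty$ this bound holds almost surely. For all $t$ we also have $\omega_r(f,ht)_p\le2^ra\|G\|_\infty$. Hence
$$|f|_\alpha\le V_1\,\Lambda\big((1+\eta)\bar w_G+2^r\|G\|_\infty\mathbf 1_{(U,\infty)}\big).$$
Since $\Lambda(\mathbf 1_{(U,\infty)})=O(U^{-s})$, this is at most $V_2$ for small $\eta$ and large $U$. So $\Pr(|f|_\alpha>V_2)\to0$.

Clipping an estimator to $[f_0-a\|G\|_\infty,\ f_0+a\|G\|_\infty]$ does not increase its loss under the prior. After clipping, the loss is $O(a^2)$. The exceptional event therefore contributes $o(a^2)$. In (G) and (P), the minimax risk is thus at least the Bayes risk minus $o(a^2)$.

**The Bayes risk.** Give the statistician the continuous observation: white noise with drift $f$ and level $\varepsilon$, or a Poisson process $\mathcal P$ with intensity $nf^2$. This can only reduce the risk. The $\lfloor1/(hL)\rfloor$ complete tiles now give independent problems.

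In (G), rescaling shows that each has Bayes risk $\varepsilon^2\operatorname{mmse}(G)$.

In (P), consider the first tile. Let $\ell_g$ be the likelihood ratio of a value $g$ of $G$ against the constant $f_0$. Then
$$\log\ell_g=2\int_0^{hL}\log\Big(1+\frac{a\,g(x/h)}{f_0}\Big)d\mathcal P-n\int_0^{hL}\big(2f_0a\,g(x/h)+a^2g(x/h)^2\big)dx.$$
We have $4na^2h=1$ and $a\to0$, and the values $g$ are bounded. By Taylor expansion and the central limit theorem, under $f_0$ the finite vector $(\log\ell_g)_g$ converges in law to $(\langle g,Z\rangle-\|g\|^2/2)_g$. This is the log-likelihood vector of the Gaussian channel.

The Bayes risk on the tile equals
$$\varepsilon^2E_{f_0}\min_v\sum_g\Pr(G=g)\,\ell_g\,\|g-v\|^2.$$
The minimum is a nonnegative continuous function of $(\ell_g)$. By the portmanteau theorem, the risk is at least $\varepsilon^2(\operatorname{mmse}(G)-o(1))$.

In both models the total Bayes risk is therefore at least
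$$a^2\big(\operatorname{mmse}(G)/L-o(1)\big).\tag{14}$$
Let $V_1\uparrow V$ and take the supremum over $G$. This proves the lower bound in (G) and (P).

**Multinomial data.** Fix $\delta>0$. Use the Poisson prior with $f_0=1$ and with $(1+\delta)n$ in place of $n$. Since $\|f\|=1+O(a)$, the function $f^\circ=f/\|f\|$ belongs to the multinomial class $\mathcal F$ with probability tending to $1$.

Put $c_N^2=E\|f\|^2$, so that $c_N\to1$. Independence of the tiles gives $\operatorname{Var}(\|f\|^2)=O(a^2h)$. Hence $E(\|f\|-c_N)^2=o(a^2)$.

With probability tending to $1$, the Poisson process has at least $n$ points. In that case choose $n$ of them at random. Their cell counts follow (M) with parameter $f^\circ$. For any multinomial estimator $\tilde f$,
$$\|c_N\tilde f-f\|\le c_N\|\tilde f-f^\circ\|+\big|c_N-\|f\|\big|.$$
Clip $c_N\tilde f$ as above, and return $1$ if there are fewer than $n$ points. If $\tilde f$ has maximal risk $R$, this Poisson estimator has Bayes risk at most $(c_N\sqrt R+o(a))^2$. Compare with (14), and let $\delta\to0$. This completes the proof of Theorem A. ∎

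## 6. Proofs of Theorem B and Corollary C

**Lower bound in Theorem B.** We use a prior of Pinsker's form. Put $\Omega=(3\pi^2)^{1/3}$, $\omega_k=\pi k/L$ and $\sigma_k^2=(\Omega/\omega_k-1)_+$. With independent standard normal $z_k$, let
$$G(x)=\sqrt{2/L}\,\sum_{k\ge1}\sigma_kz_k\sin(\omega_kx).$$
The sum is finite and vanishes at both endpoints. Since $G'(x)$ is Gaussian, Cauchy–Schwarz gives, as $L\to\infty$,
$$\Big(\frac1LE\int_0^L|G'|\Big)^2\le\frac2{\pi L}\sum_k\sigma_k^2\omega_k^2\to\frac{\Omega^3}{3\pi^2}=1.$$
Also,
$$\frac{\operatorname{mmse}(G)}L=\frac1L\sum_k\Big(1-\frac{\omega_k}\Omega\Big)_+\to\frac\Omega{2\pi}=\Big(\frac3{8\pi}\Big)^{1/3}.$$
For fixed $L$, approximate the $z_k$ in $L^2$ by finitely valued variables. By Lemma 4, inequality (8) passes to the limit. Letting $L\to\infty$ proves the bound.

**Upper bound in Theorem B.** Let $\mathsf B$ be standard Brownian motion and fix $\lambda>0$. Let $\phi$ minimize $\int_0^T(\phi')^2$ subject to $\phi(0)=0$ and $|\phi-\mathsf B|\le\lambda$ on $[0,T]$. Lifshits and Setterqvist [13] proved that $\lambda T^{-1/2}\|\phi'\|$ converges in mean square to a constant $\mathcal C$ as $T\to\infty$. Lifshits and Podchishchailov [12] showed that $\mathcal C^2=\pi^2/24$.

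Let $G$ be a tile of length $L$ with $\Lambda(\bar w_G)\le1$. Put $x=\operatorname{mmse}(G)/L$. Let $F$ be the restriction of $\bar G$ to $[0,T)$, where $T=kL$. By (F4), $E\operatorname{TV}(F)\le T$.

Let $\hat F$ be the posterior mean of $F$ given $dY=F\,dt+d\mathsf B$. By convexity, $E\operatorname{TV}(\hat F)\le T$ and $\|\hat F\|_\infty\le\|G\|_\infty$. In the finite-dimensional span of the values of $F$, we have $\hat F-F=Z-E[Z\mid Y]$, where $Z$ is the projected noise. Therefore
$$xT=E\|\hat F-F\|^2=E\int\hat F\,d\mathsf B=E\int\hat F\,d(\mathsf B-\phi)+E\int(\hat F-F)\phi'.$$
The last step uses that $\phi'$ is symmetric in law and independent of $F$.

Integration by parts bounds the first term by $\lambda(T+\|G\|_\infty)$. Cauchy–Schwarz bounds the second by $(\mathcal C+o(1))T\sqrt x/\lambda$. Letting $k\to\infty$ gives $x\le\lambda+\mathcal C\sqrt x/\lambda$. Minimizing over $\lambda$ yields $x^3\le16\mathcal C^2=2\pi^2/3$. ∎

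**Proof of Corollary C.** Consider the step function with values $\theta_i$ in (G), or $\theta_i^{1/2}$ in (P). By Lemma 1, it lies within $o(\rho_N^{1/2})$ of $f$. Averaging an estimator over cells does not increase its distance to this step function. Conversely, every estimator of the vector defines a step-function estimator of $f$. So Theorem A also holds for the discrete losses.

In (G), $\hat f_N$ commutes with adding a constant to the data. A function of total variation at most $V$ is a constant plus a function with values in $[0,V]$. This proves (i).

For (ii), use $|\Delta_u\theta(x)|=(f(x+u)+f(x))\,|\Delta_uf(x)|$. The square roots of the functions in the class satisfy $|f|_\alpha\le V/(2\sqrt{c_0})$, which gives the upper bound. For small $\delta>0$, these square roots include every $f$ with
$$\sqrt{c_0}\le f\le\sqrt{c_0+\delta}\qquad\text{and}\qquad|f|_\alpha\le\frac V{2\sqrt{c_0+\delta}}.$$
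Apply the lower bound of Theorem A to this subclass and let $\delta\to0$. ∎
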